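\documentclass[10pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\br}{\bar\rho}
\newcommand{\bmm}{\bar m}
\newcommand{\bU}{\mathbf U}
\newcommand{\bw}{\mathbf w}
\newcommand{\bb}{\mathbf b}
\newcommand{\ez}{\mathbf e_z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\er}{e_{\rm rel}}

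\title{Asymptotic stability of internal solitary waves\\ in a continuously stratified fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the stability of the small solitary waves of a continuously stratified ideal fluid. The flow obeys the Euler equations, with or without the Boussinesq approximation, in a two- or three-dimensional channel. For every stable stratification whose Korteweg-de Vries nonlinearity does not vanish, we prove that these waves are spectrally and linearly stable. We also prove their nonlinear orbital and asymptotic stability in the energy norm, among weak solutions, as long as the flow satisfies a pointwise bound which does not depend on the amplitude of the wave. The proof treats the solitary wave as a ship sailing at nearly critical speed.
\end{abstract}

\section{Introduction}

Solitary waves are commonly observed in the interior of seas and lakes, where they travel over long distances with little change of shape; see~\cite{HM}. They are exact solutions of the Euler equations for a stratified fluid, governed by the equation of Dubreil-Jacotin and Long~\cite{Long}. Their long wave theory was given by Benjamin~\cite{Ben66}, and their existence was proved by Ter-Krikorov~\cite{TK}, Kirchg\"assner~\cite{Kir}, and Bona, Bose and Turner~\cite{BBT}, among others. The present work concerns their stability.

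Stability is classical for the Korteweg-de Vries (KdV) equation, by the works of Benjamin~\cite{Ben72}, Pego and Weinstein~\cite{PW}, and Martel and Merle~\cite{MM}. For the stratified Euler equations, even spectral stability has remained open, as far as we know. The closest result is due to Klaiber~\cite{Kla}, who builds Evans functions for finite-dimensional truncations of the eigenvalue problem, and excludes small unstable eigenvalues for each truncation. Lin, Wang and Zeng~\cite{LWZ} study the opposite situation of linearly unstable steady flows. One obstacle is that a solitary wave is faster than all linear waves, so that the usual energy-momentum functional is strongly indefinite. Surface tension removes this obstacle, and conditional orbital stability is then known for one layer (Mielke~\cite{Mie}, Buffoni~\cite{Buf}) and for two homogeneous layers (Chen and Walsh~\cite{CW}). Without surface tension, Pego and Sun~\cite{PS} prove linear stability for irrotational surface waves. Let us also mention Bae, Cuccagna and Maeda~\cite{BCM}, who obtain asymptotic stability for the Euler-Poisson system, assuming that the solution stays near the orbit of the wave. A continuous stratification adds infinitely many branches of linear waves, and a vorticity which is produced throughout the fluid.

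\medskip

We consider small waves of the first mode, in a channel with a flat bottom and a rigid lid, and we prove the following.
\begin{enumerate}
\item The linearized flow is bounded in $L^2$, up to a translation and a change of speed. In particular its spectrum is purely imaginary. It decays exponentially in a weighted norm.
\item A nonlinear solution which starts close to the wave in $L^2$ stays close to its orbit, with a linear estimate which is uniform in time.
\item If this solution is global, its speed converges, and the perturbation is left behind. The convergence is exponential if the perturbation decays exponentially ahead of the wave.
\end{enumerate}
Perturbations may be three-dimensional. The first statement is unconditional. The other two are conditional, as are the results of~\cite{Mie,Buf,CW}: they hold as long as the velocity and the density variation stay below a fixed threshold, and, outside the Boussinesq approximation, as long as the density gradient stays bounded. We do not prove that this condition persists. Global existence is not known even near the state of rest; see~\cite{BCE}, and~\cite{DLS,Fra} for the Cauchy theory. The threshold does not depend on the wave, so that it may be much larger than the wave itself.

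\medskip

Our starting point is the analysis of the dead-water phenomenon by Duch\^ene~\cite[Sections 4.2 and 4.3]{Duc}. He projects the flow below a moving ship onto the long wave modes, and obtains a forced KdV equation for each of them. He then shows that a mode whose speed differs from that of the ship stays as small as the forcing, over long times. Only the critical mode accumulates the effect of the forcing.

Here the solitary wave plays the part of the ship: seen from the perturbation, it is a localized disturbance which moves at nearly critical speed. We need to handle infinitely many non-critical modes, for all times. This is done by a single identity (Lemma~\ref{L:flux}), which shows that their energy can only cross the wave from front to rear. The critical mode solves the linearized KdV equation in a weak sense, and is controlled by duality from the theorem of~\cite{PW}. We borrow three other ideas: the relative energy method~\cite{Daf}, the monotone weights of Martel and Merle~\cite{MM}, and the orthogonality condition of Friesecke and Pego~\cite{FP2}, which makes the change of speed quadratic. For lattices, the last two were combined by Mizumachi~\cite{Miz}.

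\paragraph{Outline of the paper.} Section~\ref{S:setting} contains the equations, the results, and the decomposition of the flow. The critical component is studied in Section~\ref{S:crit}, and the other ones in Section~\ref{S:noncrit}. The theorems are proved in Section~\ref{S:proof} and discussed in Section~\ref{S:end}. The construction of the waves and an elliptic estimate are given in Appendices~\ref{A:waves} and~\ref{A:ell}.

\paragraph{Notations.} The fluid domain is $\Omega=\RR\times\Sigma$. The cross-section is $\Sigma=(0,1)$ if $d=2$, and $\Sigma=\mathbb T\times(0,1)$ if $d=3$, where $\mathbb T$ is a circle of any fixed length. Its measure is normalized to one. The coordinates are $(x,z)$ or $(x,y,z)$, and $\nabla_h$ is the horizontal gradient. The longitudinal and vertical components of a field $u$ are $u_1$ and $u_d$. A transverse component which vanishes is not written. A field is \emph{tangent} if $u_d=0$ at $z=0,1$. The norm of $L^p(\Omega)$ is $|\cdot|_p$, and $(f,h)=\int_\RR fh\,dX$.

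\section{Setting of the problem}\label{S:setting}

\subsection{The basic equations}

Let $\lambda\ge0$ and $m(\rho)=1+\lambda\rho$. We consider
\begin{equation}\label{Euler}
\left\{\begin{aligned}
&\partial_t\big(m(\rho)u\big)+\dv\big(m(\rho)u\otimes u\big)+\nabla p+(\rho-\br)\ez=0,\\
&\partial_t\rho+\dv(\rho u)=0,\\
&\dv u=0,\qquad u\text{ tangent}.
\end{aligned}\right.
\end{equation}
For $\lambda>0$ these are the full Euler equations, with density $m(\rho)$ and gravity $1/\lambda$. For $\lambda=0$ they are the Euler-Boussinesq equations. The pressure of the rest state has been subtracted. The rest state $\br\in C^\infty([0,1])$ is stable:
\[
n\equiv-\br'>0,\qquad \bmm\equiv m(\br)>0\qquad\text{on }[0,1].
\]
We extend $\br$ to a decreasing diffeomorphism of $\RR$, and define a convex function $S$ by $S'(\br(z))=-z$. Thus $S''(\br)=1/n$. With $S(\rho|R)=S(\rho)-S(R)-S'(R)(\rho-R)$, the energy density is
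\[
e=\tfrac12m(\rho)|u|^2+S(\rho|\br).
\]
The last term is the available potential energy of~\cite{HMc}. Smooth solutions satisfy $\partial_te+\dv((e+p)u)=0$.

\begin{Definition}[Admissible solutions]\label{D:adm}
A bounded pair $(u,\rho)$, with $\inf m(\rho)>0$, is an \emph{admissible} solution on $[0,T)$ if the following holds.
\begin{enumerate}
\item The function $\bw\equiv(m(\rho)u,\rho-\br)$ is weakly continuous from $[0,T)$ to $L^2$, and $u(t)$ is divergence-free and tangent.
\item There is $p=p_1+p_2$, with $p_1,\nabla p_2\in L^\infty_{\rm loc}L^2$, such that~\eqref{Euler} holds weakly. The test functions are in $L^\infty H^1$, with time derivative in $L^\infty L^2$, and are tangent in the case of the first equation.
\item For $t_1=0$ and almost every $t_1$ (the \emph{good} times), for all $t_2\in[t_1,T)$, and for every bounded Lipschitz function $\chi(t,x)\ge0$,
\begin{equation}\label{locen}
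\Big[\int_\Omega\chi e\Big]_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int_\Omega e\,\partial_t\chi+(e+p)u_1\partial_x\chi .
\end{equation}
\end{enumerate}
\end{Definition}

\begin{Remark}
The flux $\int_\Sigma u_1$ is constant in $x$ and square integrable, hence zero. In~\eqref{locen} one may therefore replace $p$ with $p-\int_\Sigma p$, which belongs to $L^2$. We do not ask that $p\in L^2$, because for $\lambda>0$ the pressure may have different limits at both ends of the channel~\cite{CCFOP}. Solutions with $(u,\rho-\br)$ bounded and continuous in $H^3$ are admissible.
\end{Remark}

\subsection{The solitary waves}

The largest speed of linear long waves, $c_0$, and the first mode $\phi>0$ are defined by
\begin{equation}\label{SL}
-c_0^2(\bmm\phi')'=n\phi,\qquad\phi(0)=\phi(1)=0,\qquad\int_0^1n\phi^2=c_0^2\int_0^1\bmm\phi'^2=1 .
\end{equation}
We set
\[
I=\int_0^1\bmm\phi^2,\qquad J=\int_0^1\bmm\phi'^3,\qquad K=\int_0^1\bmm'\phi\phi'^2 .
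\]
An integration by parts and~\eqref{SL} give
\begin{equation}\label{JK}
\int_0^1\bmm\phi\phi'\phi''=-\frac{J+K}2,\qquad\int_0^1n\phi^2\phi'=c_0^2\,\frac{J-K}2 .
\end{equation}
\emph{We assume throughout that $J\ne0$.} This is the usual condition that the nonlinear coefficient of the KdV equation does not vanish. When $\lambda=0$ it reads $\int n'\phi^3\ne0$, and holds for instance if $n$ is strictly monotone. Let
\[
\beta=\frac{c_0^3I}2,\qquad\kappa=\frac{2I}{3J},\qquad Q_s(X)=\frac{3s}2\sech^2\frac{\sqrt s\,X}2,\qquad Q=Q_1,\qquad\tilde Q=\partial_sQ_s|_{s=1} .
\]
One has $Q_s''-sQ_s+Q_s^2=0$ and $(Q,\tilde Q)>0$.

A wave of speed $c$ is described by the displacement $\eta(x,z)$ of the lines of constant density, which solves Long's equation
\begin{equation}\label{Long}
\dv\big(\bmm(z-\eta)\nabla\eta\big)+\tfrac12\bmm'(z-\eta)|\nabla\eta|^2+c^{-2}n(z-\eta)\,\eta=0,\qquad\eta|_{z=0,1}=0 .
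\end{equation}
Its velocity and density, $\bU_c=(U,R)$, and its pressure are
\begin{gather*}
U=c(\partial_z\eta,-\partial_x\eta),\qquad R=\br(z-\eta),\\
P=\tfrac12c^2m(R)\big(1-|\nabla(z-\eta)|^2\big)-\int_{z-\eta}^z\big(R-\br(z')\big)\,dz' .
\end{gather*}
With $\cD=U\cdot\nabla-c\partial_x$, they satisfy
\begin{equation}\label{steady}
m(R)\cD U+\nabla P+(R-\br)\ez=0,\qquad\cD R=0,\qquad\cD\eta=U_d,\qquad S'(R)=\eta-z .
\end{equation}
The existence of small waves is classical~\cite{TK,Kir}. We need it in the following form, which is proved in Appendix~\ref{A:waves}.

\begin{Proposition}\label{P:waves}
There are $s_0>0$ and a smooth function $\mathfrak c(\mu)=c_0+\beta\mu+O(\mu^2)$ such that, for small $\eps>0$ and $|s-1|\le s_0$, equation~\eqref{Long} with $c=\mathfrak c(\eps^2s)$ has a solution $\eta=\eps^2H_{\eps,s}(\eps x,z)$. It is even in $x$ and smooth in $s$, and for $j=0,1,2$,
\[
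\lim_{\eps\to0}\ \sup_{|s-1|\le s_0}\big\|\cosh(X/2)\,\partial_s^j\big(H_{\eps,s}-\kappa Q_s\phi\big)\big\|_{H^6(\RR\times(0,1))}=0 .
\]
\end{Proposition}

For a given $\eps$, we label these waves by $s$ or by $c$, and we set $c_*=\mathfrak c(\eps^2)$. When $d=3$ they do not depend on $y$.

\subsection{Description of the results}

In the frame of the wave $\bU_{c_*}$, the linearized equations for $V=(v,\theta)$ are
\begin{equation}\label{lin}
m(R)\big(\partial_tv+\cD v+v\cdot\nabla U\big)+\lambda\theta\,\cD U+\nabla\pi+\theta\ez=0,\qquad
\partial_t\theta+\cD\theta+v\cdot\nabla R=0 .
\end{equation}
They define a group $e^{t\mathbb A}$ on the space $\mathsf H$ of pairs in $L^2$ such that $v$ is divergence-free and tangent. Differentiating the family of waves gives $\mathbb A\partial_x\bU=0$ and $\mathbb A\partial_c\bU=-\partial_x\bU$.

\begin{Theorem}[Linear stability]\label{T:lin}
There are positive constants $\eps_0,a,b,C$ such that the following holds for $\eps\le\eps_0$. For every $V_0\in\mathsf H$ and $t\ge0$, one has
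\[
e^{t\mathbb A}V_0=\tilde c\,\partial_c\bU-\tilde\xi(t)\,\partial_x\bU+V(t),
\]
where $\tilde c$ is constant, $|\tilde c|+|\tilde\xi(0)|+|\tilde\xi'|\le C_\eps|V_0|_2$, and
\[
|V(t)|_2\le C|V_0|_2,\qquad|e^{a\eps x}V(t)|_2\le Ce^{-b\eps^3t}|e^{a\eps x}V_0|_2 .
\]
Moreover, the spectrum of $\mathbb A$ in $\mathsf H$ is contained in $i\RR$.
\end{Theorem}

\begin{Theorem}[Nonlinear stability]\label{T:nl}
Let $\Lambda\ge1$. There are positive constants $\delta_0,\eps_0,a,b,C$, depending only on $\br,\lambda,\Sigma,\Lambda$, and for each $\eps\le\eps_0$ positive constants $\delta_\eps,C_\eps$, with the following property. Let $(u,\rho)$ be an admissible solution on $[0,T)$, $T\le\infty$, such that
\begin{equation}\label{H}
|u(t)|_\infty+|\rho(t)-\br|_\infty\le\delta_0,\qquad\big|\nabla\big(m(\rho(t))-\bmm\big)\big|_\infty\le\Lambda\qquad(0\le t<T),
\end{equation}
and $\delta\equiv|(u,\rho)(0)-\bU_{c_*}|_2\le\delta_\eps$. Then there are Lipschitz functions $c(t)$ and $\xi(t)$ such that
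\[
V(t)=(u,\rho)(t)-\bU_{c(t)}(\cdot-\xi(t))
\]
has the following properties.
\begin{enumerate}
\item One has $|V(t)|_2\le C\delta$ on $[0,T)$, and $|c-c_*|+|\dot\xi-c_*|\le C_\eps\delta$.
\item If $T=\infty$, then $c(t)$ has a limit as $t\to\infty$, and
\[
\lim_{t\to\infty}\int_{\{x>\frac12(c_0+c_*)t\}}|V(t)|^2=0 .
\]
\item One has $|e^{a\eps(x-\xi(t))}V(t)|_2\le Ce^{-b\eps^3t}|e^{a\eps(x-\xi(0))}V(0)|_2$ on $[0,T)$.
\end{enumerate}
\end{Theorem}

When $\lambda=0$, the second condition in~\eqref{H} is void, and no regularity is required. In all cases, we obtain conditional stability in the sense of~\cite{Mie}, under an arbitrarily large bound in a stronger norm.

\begin{Corollary}\label{C:cond}
For small $\eps$ and every $B>0$, there is $\delta_{\eps,B}>0$ such that the conclusions of Theorem~\ref{T:nl} hold for all solutions with $\delta\le\delta_{\eps,B}$ and $(u,\rho-\br)\in C([0,T);H^3)$ bounded by $B$.
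\end{Corollary}

\subsection{Decomposition of the flow}\label{S:dec}

Until the end of Section~\ref{S:nlproof}, $(u,\rho)$ is as in Theorem~\ref{T:nl}. We compare it with the wave of parameter $s$ centered at $\xi$, still denoted by $(U,R,P)$, and we write
\[
V=(v,\theta)=(u-U,\rho-R),\qquad\pi=p-P,\qquad X=\eps(x-\xi),\qquad\tau=\beta\eps^3t,\qquad E=\sech(X/2).
\]
Dots are derivatives in $t$, and $\nabla$ is the gradient in the original variables. \emph{Integrals over $\Omega$ are now taken with respect to $dX=\eps\,dx$.} The corresponding norm and scalar product are $\|\cdot\|=\eps^{1/2}|\cdot|_2$ and $\langle\cdot,\cdot\rangle$. Implicit constants do not depend on $\eps$, on time, or on the solution. The symbol $o(1)$ refers to $\eps\to0$, with the same uniformity.

\paragraph{Choice of the parameters.} Let $\bw_s=(m(R)U,R-\br)$, so that $\bw-\bw_s=(m(\rho)v+\lambda\theta U,\theta)$. We use two kinds of test functions:
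\[
\Theta_s=\big(U,\ \eta-\tfrac\lambda2|U|^2\big),\qquad
\Theta[h]=\big(c_0h\phi',\ -c_0\eps h'\phi,\ h\phi\big)\quad\text{for }h=h(X).
\]
In both cases the velocity part is divergence-free and tangent. The first one is the gradient of $e$ with respect to $\bw$, at $\bw_s$, and
\begin{equation}\label{erel}
\er\equiv e(\bw)-e(\bw_s)-\Theta_s\cdot(\bw-\bw_s)=\tfrac12m(\rho)|v|^2+S(\rho|R).
\end{equation}
This is comparable to $|V|^2$. By Proposition~\ref{P:waves},
\begin{equation}\label{expw}
\bw_s=\eps^2\kappa Q_s\,(c_0\bmm\phi',0,n\phi)+o(\eps^2)E,\qquad\Theta_s=\eps^2\kappa Q_s\,(c_0\phi',0,\phi)+o(\eps^2)E,
\end{equation}
and these expansions may be differentiated in $X$, $z$ and $s$. Hence, for $s=1+o(1)$,
\begin{equation}\label{pair}
\begin{aligned}
\langle\partial_s\bw_s,\Theta_s\rangle&=\eps^4\big(2\kappa^2(Q,\tilde Q)+o(1)\big),&\langle\partial_x\bw_s,\Theta_s\rangle&=\textstyle\int\partial_xe(\bw_s)=0,\\
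\langle\partial_s\bw_s,\Theta[h]\rangle&=O(\eps^2),&\langle\partial_x\bw_s,\Theta[h]\rangle&=\eps^3\big(2\kappa(Q',h)+o(1)\big).
\end{aligned}
\end{equation}
We fix $h_*\in C_c^\infty(\RR)$ with $(Q',h_*)=1$, and we determine $s$ and $\xi$ by
\begin{equation}\label{orth}
\eps^{-2}\langle\bw-\bw_s,\Theta_s\rangle=0,\qquad\langle\bw-\bw_s,\Theta[h_*]\rangle=0 .
\end{equation}
By~\eqref{pair}, the Jacobian matrix with respect to $(\eps^2s,\eps^3\xi)$ is triangular and uniformly invertible, up to an error $O(\eps^{-2}\|V\|)$. If $\delta_\eps$ is small, the implicit function theorem therefore gives a solution at $t=0$, with
\begin{equation}\label{init}
|V(0)|_2\lesssim\delta,\qquad|s(0)-1|\le C_\eps\delta .
\end{equation}
The left-hand sides of~\eqref{orth} are Lipschitz in time, by~\eqref{Euler}. Let $[0,T_*)$ be the largest interval on which this solution can be continued as a locally Lipschitz function with $|s-1|<\eps^{20}$. On this interval,~\eqref{erel}, \eqref{orth}, and~\eqref{locen} with $\chi=1$ give
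\[
\int\er(t)\le\int\er(0)+\int e(\bw_{s(0)})-\int e(\bw_{s(t)})\lesssim\|V(0)\|^2+|s(t)-s(0)| .
\]
Thus, for $\delta_\eps$ small,
\begin{equation}\label{small}
\|V\|\lesssim\eps^{10},\qquad|V|_\infty\lesssim\delta_0+\eps^2\qquad\text{on }[0,T_*).
\end{equation}
In particular the Jacobian matrix stays invertible. Its entries are continuous in time, since $\bw$ is weakly continuous. Hence $T_*<T$ is possible only if $|s-1|$ reaches $\eps^{20}$. We work on $[0,T_*)$, and we shall exclude this in Section~\ref{S:nlproof}.

\paragraph{Critical and non-critical components.} We split
\[
V=q\,\bb+r,\qquad\bb=(c_0\phi',0,n\phi),\qquad q=c_0\int_\Sigma\bmm\phi'v_1 .
\]
The vector $\bb$ is the right-going long wave of the first mode. The map $V\mapsto r$ is a bounded projection of $L^2(\Sigma)$ which annihilates $\bb$. The vertical velocity $v_d$ is a component of $r$. Incompressibility and~\eqref{SL} give
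\begin{equation}\label{qx}
\partial_xq=-c_0^{-1}\int_\Sigma n\phi\,v_d,\qquad\text{whence}\qquad|q|_\infty\lesssim|V|_2\lesssim\eps^9 .
\end{equation}

Let $a\in(0,1/16]$, to be fixed in Proposition~\ref{P:mono}. For $\ell\ge0$ we set
\[
\omega_\ell(X)=\frac{e^{aX}}{1+e^{2a(X-\ell)}},\qquad\chi_\ell(X)=\int_{-\infty}^X\omega_\ell^2=\frac1{2a}\,\frac{e^{2aX}}{1+e^{2a(X-\ell)}} .
\]
These weights increase with $\ell$. One has $\omega_\ell=e^{a\ell}\omega_0(\cdot-\ell)$, $\chi_\ell=e^{2a\ell}\chi_0(\cdot-\ell)$, and $\omega_0=\frac12\sech(aX)$. The perturbation will be measured by
\[
\cN_\ell=\|\omega_\ell V\|+\eps^{-1}\|\omega_\ell r\| .
\]
The factor $\eps^{-1}$ expresses that the non-critical components are smaller than the critical one. By~\eqref{small} and~\eqref{qx},
\begin{equation}\label{qH1}
\|\omega_0q\|+\|\omega_0\partial_Xq\|\lesssim\cN_0\lesssim\eps^9 .
\end{equation}

\section{The critical component}\label{S:crit}

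Let $\Theta=(W,\vartheta)$ be one of our test functions. Subtracting~\eqref{steady} from the weak form of~\eqref{Euler}, we obtain, for almost every $t$,
\begin{equation}\label{mom}
\begin{aligned}
\frac d{dt}\langle\bw-\bw_s,\Theta\rangle={}&\cL(V,\Theta)+(\dot\xi-c)\big(\langle\partial_x\bw_s,\Theta\rangle-\langle\bw-\bw_s,\partial_x\Theta\rangle\big)\\
&-\dot s\big(\langle\partial_s\bw_s,\Theta\rangle-\langle\bw-\bw_s,\partial_s\Theta\rangle\big)+O\Big(\int|V|^2|\nabla\Theta|\Big),
\end{aligned}
\end{equation}
where the linear part is
\[
\cL(V,\Theta)=\int m(R)\big(v\cdot\cD W+U\cdot(v\cdot\nabla W)\big)+R\,v\cdot\nabla\vartheta+\theta\big(\cD\vartheta+\lambda U\cdot\cD W-W_d\big).
\]
The linearized KdV operator and its adjoint are
\[
\cA f=(-f''+f-2Qf)',\qquad\cA^*h=h'''-h'+2Qh' .
\]
In this section $h\in C_c^\infty(\RR)$. The terms $o(1)$ depend on $h$, uniformly when $h$ is bounded in $C^4$ and supported in a fixed interval.

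\begin{Lemma}[Consistency]\label{L:cons}
One has $\cL(V,\Theta_s)=0$, and
\[
\cL(V,\Theta[h])=2\beta\eps^3\big((q,\cA^*h)+o(1)\cN_0\big).
\]
\end{Lemma}

\begin{proof}
\emph{Step 1: The energy.} Let $\Theta=\Theta_s$. The coefficient of $\theta$ is $\cD\eta-U_d=0$. By~\eqref{steady}, the coefficient of $v$ is
\[
-\nabla P-(R-\br)\ez+\tfrac12\nabla|U|^2+R\nabla\eta=\nabla\Big(\tfrac12|U|^2-P+\int_{z-\eta}^z\br\Big).
\]
This is the gradient of a decaying function, so it is orthogonal to $v$.

\smallskip
\emph{Step 2: Rules of computation.} Let $\Theta=\Theta[h]$. Only the average of $V$ in $y$ contributes, so we may write $v_1=\partial_z\psi$ and $v_d=-\partial_x\psi$, where $\psi=\int_0^zv_1$ vanishes at $z=0,1$. For $f(X,z)$ compactly supported in $X$, one has
\begin{equation}\label{ibp}
\int fv_d=\eps\int\psi\,\partial_Xf .
\end{equation}
Recall that $\|\omega_0r\|\le\eps\cN_0$. In a term of order $\eps^3$, we may thus replace $v_1,\psi,\theta$ with $c_0q\phi'$, $c_0q\phi$, $qn\phi$. We may also discard coefficients which are $o(\eps^3)$, and coefficients of $v_d$ which are $o(\eps^2)$. Each of these operations costs $o(\eps^3)\cN_0$.

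\smallskip
\emph{Step 3: The rest state.} Let us first replace $(U,R)$ with $(0,\br)$. By~\eqref{ibp} and~\eqref{SL},
\[
\int\br\,v\cdot\nabla\vartheta=\int nh\phi\,v_d=\eps c_0^2\int h'\bmm\phi'v_1 .
\]
The corresponding part of $\cL$ is therefore exactly
\[
-\eps(c-c_0)\int h'\big(c_0\bmm\phi'v_1+\phi\theta\big)+cc_0\eps^3\int h'''\bmm\phi\psi .
\]
Since $c-c_0=\beta\eps^2+o(\eps^2)$, it contributes $2\beta\eps^3(q,h'''-h')$.

\smallskip
\emph{Step 4: The wave.} Let $A=\kappa Q$. To leading order,
\[
U=c_0\eps^2(A\phi',-\eps A'\phi),\qquad R-\br=\eps^2nA\phi,\qquad m(R)-\bmm=-\eps^2\bmm'A\phi .
\]
Up to negligible terms, the remaining coefficients in $\cL$ are
\begin{align*}
\text{for }v_1:&\quad\eps^3\big(c_0^2\bmm'\phi\phi'+2c_0^2\bmm\phi'^2+n\phi^2\big)Ah'-\eps^3c_0^2\bmm\phi\phi''A'h,\\
\text{for }v_d:&\quad\eps^2\big(c_0^2\bmm\phi'\phi''+n\phi\phi'\big)Ah=-\eps^2c_0^2\bmm'\phi'^2Ah,\\
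\text{for }\theta:&\quad\eps^3c_0\phi\phi'(Ah'-A'h)-\eps^3\lambda c_0^3\phi'^2Ah' .
\end{align*}
We apply Step 2, and use~\eqref{JK} and $\bmm'=-\lambda n$. The three lines contribute $c_0^3\eps^3$ times the scalar product of $q$ with, respectively,
\[
\frac{5J+K}2Ah'+\frac{J+K}2A'h,\qquad-K(Ah)',\qquad\frac{J-K}2(Ah'-A'h)+KAh' .
\]
The sum of these functions is $3JAh'$. Since $3c_0^3J\kappa=4\beta$, the lemma follows.
\end{proof}

\begin{Proposition}\label{P:kdv}
Let $M[h]=\frac12\langle\bw-\bw_s,\Theta[h]\rangle$ and $\gamma=\kappa(\dot\xi-c)/\beta$. For small $\eps$, one has
\begin{gather}
M[h]=(q,h)+o(1)\cN_0,\qquad|(q,h_*)|+|(q,Q)|=o(1)\cN_0,\label{k1}\\
|\gamma|+\eps^{-1}|\dot s|\lesssim\cN_0,\qquad|\dot s|\lesssim\eps^{-2}\cN_0^2,\label{k2}\\
\frac d{d\tau}M[h]=(q,\cA^*h)+\gamma\,(Q',h)+o(1)\cN_0 .\label{k3}
\end{gather}
\end{Proposition}

\begin{proof}
One has $\bw-\bw_s=q\,(c_0\bmm\phi',0,n\phi)+O(|r|+\eps^2|V|+|V|^2)$. With~\eqref{SL}, \eqref{expw} and~\eqref{orth}, this gives~\eqref{k1}.

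We take $\Theta=\Theta_s$ in~\eqref{mom}. The left-hand side and the linear part vanish, so that
\[
\eps^4|\dot s|\lesssim\eps^3|\gamma|\cN_0+\eps^2|\dot s|\cN_0+\eps^2\cN_0^2 .
\]
As $\cN_0\lesssim\eps^9$, we get $|\dot s|\lesssim\eps^{-2}\cN_0(\cN_0+|\gamma|)$. We now take $\Theta=\Theta[h]$ and divide by $2\beta\eps^3$. By Lemma~\ref{L:cons} and~\eqref{pair}, equation~\eqref{k3} holds with the error
\[
o(1)(\cN_0+|\gamma|)+O\big(\eps^{-2}|\gamma|\cN_0+\eps^{-1}|\dot s|+\eps^{-3}\cN_0^2\big)=o(1)(\cN_0+|\gamma|).
\]
Since $M[h_*]=0$, the choice $h=h_*$ yields $|\gamma|\lesssim\cN_0$. Both~\eqref{k2} and~\eqref{k3} follow.
\end{proof}

\section{The non-critical components}\label{S:noncrit}

We estimate the energy which lies ahead of an observer moving faster than $c_0$. Let $x_0(t)$ be a Lipschitz function, and
\begin{equation}\label{obs}
\dot x_0\ge c_\flat\equiv c_0+\tfrac14\beta\eps^2,\qquad\chi=\chi_0\big(\eps(x-x_0)\big),\qquad g=\omega_0\big(\eps(x-x_0)\big).
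\end{equation}
Then $\partial_x\chi=\eps g^2$, $g^2\le2a\chi$, and $|\partial_x^2(g^2)|\le4a^2\eps^2g^2$.

\subsection{The relative energy}

\begin{Lemma}\label{L:rel}
For every good time $t_1$ and every $t_2\ge t_1$,
\begin{equation}\label{rel}
\Big[\int\chi\er\Big]_{t_1}^{t_2}+\eps\int_{t_1}^{t_2}\!\!\int g^2\big((\dot x_0-u_1)\er-\pi v_1\big)\le\int_{t_1}^{t_2}\!\!\int\chi\cS,
\end{equation}
where
\begin{equation}\label{source}
|\cS|\lesssim\eps^3E\,|V|\,\big(|V|+\eps^{-1}|r|+\cN_0\big).
\end{equation}
The same holds with $\chi=1$ and $g=0$.
\end{Lemma}

\begin{proof}
Let $(U^\sharp,R^\sharp)=-(\dot\xi-c)\partial_x\bU+\dot s\,\partial_s\bU$, and $D=\partial_t+u\cdot\nabla$. For a smooth solution,~\eqref{Euler} and~\eqref{steady} give
\begin{align*}
m(\rho)Dv+\nabla\pi+\theta\ez&=-\lambda\theta\,\cD U-m(\rho)\big(v\cdot\nabla U+U^\sharp\big),\\
D\,S(\rho|R)=-S''(R)\,\theta\,DR&=\theta v_d-\theta\,v\cdot\nabla\eta-S''(R)\,\theta R^\sharp .
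\end{align*}
Hence $\partial_t\er+\dv(\er u+\pi v)=\cS$, with
\[
\cS=-m(\rho)\,v\cdot(v\cdot\nabla U)-\theta\,v\cdot(\nabla\eta+\lambda\cD U)-m(\rho)\,v\cdot U^\sharp-S''(R)\,\theta R^\sharp .
\]
Now let $(u,\rho,p)$ be any smooth triple with $\dv u=0$, and let $\mathcal R$ denote the left-hand sides of the first two equations of~\eqref{Euler}. In view of~\eqref{erel}, the same computation gives
\[
\partial_t\er+\dv(\er u+\pi v)-\cS=\partial_te+\dv\big((e+p)u\big)-\Theta_s\cdot\mathcal R .
\]
Here the derivatives of $(u,\rho,p)$ appear only in conservation form, with Lipschitz coefficients. The identity therefore extends to admissible solutions, by reflection across the walls and mollification. Thus~\eqref{rel} is the difference between~\eqref{locen} and the weak form of~\eqref{Euler} tested against $\chi\Theta_s$.

Finally, $\partial_xU$, $\partial_x\eta$ and $\cD U$ are $O(\eps^3E)$. The larger coefficients $\partial_zU$ and $\partial_z\eta$ are $O(\eps^2E)$, but they are multiplied by $v_d$, and $|v_d|\le|r|$. By~\eqref{k2}, $(U^\sharp,R^\sharp)=O(\eps^3E\cN_0)$. This proves~\eqref{source}.
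\end{proof}

\subsection{The work of the pressure}

Let $\varrho$ be a function such that $\varrho>0$, and $\varrho$, $1/\varrho$, $\nabla\varrho$ are bounded. Let $F\in L^2$ have zero mean on each cross-section. We denote by $\Xi_\varrho[F]$ the tangent field in $L^2$ such that $\dv\Xi=F$ and $\varrho\,\Xi$ is a gradient. The next lemma is proved in Appendix~\ref{A:ell}.

\begin{Lemma}\label{L:ell}
This field exists and is unique. There is $\alpha>0$ such that, for every positive weight $w(x)$ with $|w'|\le\alpha w$, and for $j\in\{2,3,4\}$,
\[
|w\,\Xi_\varrho[F]|_j+|w\nabla\Xi_\varrho[F]|_j\lesssim|wF|_j,\qquad
\big|w\big(\Xi_\varrho[F]-\Xi_{\bmm}[F]\big)\big|_2\lesssim\big|w(\varrho-\bmm)\Xi_\varrho[F]\big|_2 .
\]
The constants depend on $\varrho$ only through the above bounds.
\end{Lemma}

For small $\eps$, the lemma applies to all the products of powers of $g$ and $E$ used below. We define
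\[
\Phi=g^{-2}\big(\Xi_{\bmm}[g^2v_1]\big)_d .
\]
Then $\Phi\in H^1_0(\Omega)$ and $\|g\Phi\|\lesssim\|gv_1\|$.

\begin{Lemma}\label{L:press}
For almost every $t$,
\[
\Big|\int g^2(\pi v_1-\theta\Phi)\Big|\lesssim\eps^2\|gEV\|\,\|gV\|+\eps^4\|gV\|^2+\int g^2|V|^3 .
\]
\end{Lemma}

\begin{proof}
Write $m=m(\rho)$. By~\eqref{H} and the mass equation, $m$ is Lipschitz in space and time, and $Dm=0$. Let $G\in H^1$ be a tangent gradient field. It is orthogonal to the divergence-free tangent fields. Testing the momentum equation against $G/m$, we find
\[
\int p\,\dv(G/m)=\int(\rho-\br)\,G_d/m-u\otimes u:\nabla G .
\]
On the left, the contribution of $p_2$ stands for $-\int\nabla p_2\cdot G/m$. By separability, the exceptional set of times can be chosen independent of $G$. We may thus take $G=m\Xi$, where $\Xi=\Xi_m[g^2v_1]$, which decays exponentially. We also multiply the first equation of~\eqref{steady} by $\Xi$, and note that $\partial_xU$ is orthogonal to $G$. The difference of the two identities is
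\begin{equation}\label{pid}
\int g^2\pi v_1=\int\theta\,\Xi_d+\lambda\theta\,\cD U\cdot\Xi-\big(U\otimes v+v\otimes U+v\otimes v\big):\nabla(m\Xi).
\end{equation}

By Lemma~\ref{L:ell} with $w=g^{-1}$ and $j=2$, the terms which contain $U$ are $O(\eps^2\|gEV\|\,\|gV\|)$. With $w=g^{-4/3}$ and $j=3$, H\"older's inequality bounds the term in $v\otimes v$ by $C\int g^2|v|^3$. With $w=g^{-2}$ and $j=4$, the Sobolev embedding and~\eqref{small} give
\[
|g^{-2}\Xi|_\infty\lesssim|v|_4\le|v|_2^{1/2}|v|_\infty^{1/2}\lesssim\eps^4 .
\]
Finally $|m-\bmm|\lesssim\eps^2E+|\theta|$. The second estimate of the lemma, and the first one with $w=E/g$, yield
\[
\|g^{-1}(\Xi_d-g^2\Phi)\|\lesssim\eps^2\|g^{-1}E\,\Xi\|+|g^{-2}\Xi|_\infty\|g\theta\|\lesssim\eps^2\|gEV\|+\eps^4\|gV\| .
\]
We may therefore replace $\Xi_d$ with $g^2\Phi$ in the first term of~\eqref{pid}.
\end{proof}

The next lemma is the main point of the proof. It says that the energy of linear waves travels at most at speed $c_0$, and that only the critical component reaches this speed.

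\begin{Lemma}\label{L:flux}
Let $e_0=\frac12(\bmm|v|^2+\theta^2/n)$. There are $\kappa_0,C_0>0$, independent of $a$ and $\eps$, such that
\[
\int g^2(c_0e_0-\theta\Phi)\ge\kappa_0\|gr\|^2-C_0a^2\eps^2\|gV\|^2 .
\]
\end{Lemma}

\begin{proof}
Write $\Xi_{\bmm}[g^2v_1]=\nabla f/\bmm$. Then $\partial_zf=\bmm g^2\Phi$ and $\Delta_hf+\bmm\,\partial_z(g^2\Phi)=\bmm g^2v_1$. Differentiating in $z$, we get
\[
\dv\big(\bmm\nabla(g^2\Phi)\big)=\partial_z(\bmm g^2v_1).
\]
We test this equation against $\Phi$:
\[
\int g^2\bmm\,v_1\partial_z\Phi=\int g^2\bmm|\nabla\Phi|^2-\frac12\int\partial_x^2(g^2)\,\bmm\Phi^2 .
\]
Now we write $v_1^2=(v_1-\partial_z\Phi)^2+2v_1\partial_z\Phi-(\partial_z\Phi)^2$, and we complete the square in $\theta$. If $v_\perp$ denotes the components of $v$ other than $v_1$, the result is
\begin{equation}\label{squares}
\begin{aligned}
\frac2{c_0}\int g^2(c_0e_0-\theta\Phi)={}&\int g^2\Big(\bmm|v_\perp|^2+\bmm(v_1-\partial_z\Phi)^2+\frac1n\Big(\theta-\frac{n\Phi}{c_0}\Big)^2+2\bmm|\nabla_h\Phi|^2\Big)\\
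&+\int g^2\Big(\bmm(\partial_z\Phi)^2-\frac{n\Phi^2}{c_0^2}\Big)-\int\partial_x^2(g^2)\,\bmm\Phi^2 .
\end{aligned}
\end{equation}
The last integral is $O(a^2\eps^2\|gV\|^2)$.

Let $\Phi=c_0\hat q\,\phi+\Phi^\perp$, where $\hat q$ does not depend on $z$ and $\int_0^1n\phi\Phi^\perp dz=0$. Since $c_0^{-2}$ is the lowest eigenvalue of~\eqref{SL}, and is simple, the second integral on the right of~\eqref{squares} controls $\|g\partial_z\Phi^\perp\|^2+\|g\Phi^\perp\|^2$. Let $\bar q$ be the average of $\hat q$ in $y$, so that $\bar q=\hat q$ if $d=2$. By Poincar\'e's inequality, $\|g(\hat q-\bar q)\|\lesssim\|g\nabla_h\Phi\|$. Moreover,
\begin{align*}
v_1-c_0\bar q\phi'&=(v_1-\partial_z\Phi)+\partial_z\Phi^\perp+c_0(\hat q-\bar q)\phi',\\
\theta-\bar qn\phi&=(\theta-n\Phi/c_0)+n\Phi^\perp/c_0+(\hat q-\bar q)n\phi .
\end{align*}
The first two integrals thus control $\|g(V-\bar q\,\bb)\|^2$. This controls $\|gr\|^2$, because the projection $V\mapsto r$ annihilates $\bb$.
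\end{proof}

\subsection{The monotonicity estimate}

\begin{Proposition}\label{P:mono}
One can choose $a$, $\delta_0$ and $\kappa_1>0$ so that the following holds for small $\eps$. Under~\eqref{obs}, for every good time $\tau_1$ and every $\tau_2\ge\tau_1$,
\begin{equation}\label{mono}
\Big[\int\chi\er\Big]_{\tau_1}^{\tau_2}+\kappa_1\int_{\tau_1}^{\tau_2}\big(\|gV\|^2+\eps^{-2}\|gr\|^2\big)d\tau
\le C\sup\Big(\frac{\chi E}{\omega_0^4}\Big)\int_{\tau_1}^{\tau_2}\|\omega_0^2V\|\,\cN_0\,d\tau .
\end{equation}
The same holds with $\chi=1$ and $g=0$.
\end{Proposition}

\begin{proof}
One has $\dot x_0\er\ge c_\flat\er$, and $|\er-e_0|+|u_1\er|\lesssim(\eps^2E+|V|)|V|^2$. Since $|V|^3\lesssim|q|^3+|r|^3$, the bounds~\eqref{small} and~\eqref{qx} give
\[
\int g^2|V|^3\lesssim\eps^9\|gV\|^2+(\delta_0+\eps^2)\|gr\|^2 .
\]
This splitting is the reason why $\delta_0$ need not depend on $\eps$. Decreasing $\kappa_0$, we may assume that $\frac14\beta e_0\ge\kappa_0|V|^2$. We fix $a$ such that $C_0a^2\le\kappa_0/4$, and then we take $\delta_0$ and $\eps$ small. Lemmas~\ref{L:press} and~\ref{L:flux}, with Young's inequality, yield
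\[
\int g^2\big((\dot x_0-u_1)\er-\pi v_1\big)\ge\frac{\kappa_0}2\big(\|gr\|^2+\eps^2\|gV\|^2\big)-C\eps^2\int\chi E|V|^2 .
\]
We insert this in~\eqref{rel}, and use $d\tau=\beta\eps^3dt$. By~\eqref{source}, the right-hand side is at most
\[
C\int_{\tau_1}^{\tau_2}\!\!\int\chi E\,|V|\,\big(|V|+\eps^{-1}|r|+\cN_0\big)\,d\tau,
\]
and the Cauchy-Schwarz inequality gives~\eqref{mono}.
\end{proof}

\section{Proof of the stability results}\label{S:proof}

\subsection{Local decay of the perturbation}\label{S:loc}

Let $\tau_1$ be a good time, and $\tau_1<\tau_2<\beta\eps^3T_*$. We introduce the finite quantities
\[
Y_\ell^2=\int_{\tau_1}^{\tau_2}\cN_\ell^2\,d\tau,\qquad Z^2=\int_{\tau_1}^{\tau_2}\|\omega_0^2V\|^2d\tau,\qquad Z_0^2=\int\chi_0(X)\,\er(\tau_1).
\]
By~\eqref{k2} and~\eqref{qH1}, $\dot\xi\ge c_\flat$. We apply Proposition~\ref{P:mono} with $x_0=\xi+\ell/\eps$, and multiply by $e^{2a\ell}$. Since $\chi_\ell E\lesssim e^{2aX}E\lesssim\omega_0^4$, we obtain
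\begin{equation}\label{Yl0}
\int\chi_\ell\,\er(\tau_2)+Y_\ell^2\lesssim\int\chi_\ell\,\er(\tau_1)+ZY_0 .
\end{equation}
As $Y_0\le Y_\ell$ and $\chi_\ell\le e^{2a\ell}\chi_0$, it follows that
\begin{equation}\label{Yl}
Y_\ell\le C_1\big(e^{a\ell}Z_0+Z\big).
\end{equation}
The constants in~\eqref{Yl0} and~\eqref{Yl} \emph{do not depend on $\ell$}. It remains to estimate $Z$. For this we use the following result, where $L^2_{a}=\{f:e^{aX}f\in L^2(\RR)\}$, and $H^3_{a}$ is defined likewise.

\begin{Theorem}[Pego and Weinstein {\cite[Theorem 4.2, case of the KdV equation]{PW}}]\label{T:PW}
Let $0<a<1/\sqrt3$. The operator $\cA$, with domain $H^3_a$, generates a strongly continuous semigroup on $L^2_a$. Zero is an isolated eigenvalue, whose generalized eigenspace is spanned by $Q'$ and $\tilde Q$. On the complementary spectral subspace, the semigroup decays exponentially.
\end{Theorem}

The adjoint semigroup acts on $L^2_{-a}$, and its generator $\cA^*$ has domain $H^3_{-a}$. By duality,
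\begin{equation}\label{dual}
(h,Q')=(h,\tilde Q)=0\quad\Longrightarrow\quad(e^{\sigma\cA^*}h,Q')=0\quad\text{and}\quad\lim_{\sigma\to\infty}\|e^{\sigma\cA^*}h\|_{L^2_{-a}}=0 .
\end{equation}

\begin{Lemma}\label{L:mom}
Let $h\in C_c^\infty(\RR)$ and $\nu>0$. There are $\ell$ and $C'$, depending on $h$ and $\nu$, such that for $\eps$ small enough in terms of $h$ and $\nu$,
\[
\|(q,h)\|_{L^2(\tau_1,\tau_2)}\le C\nu\,Y_\ell+C'Z_0 .
\]
The constant $C$ does not depend on $h$ or $\nu$.
\end{Lemma}

\begin{proof}
\emph{Step 1: The neutral directions.} Since $(h_*,Q')=1$, $(Q,Q')=0$ and $(Q,\tilde Q)\ne0$, we can write $h=h^0+\alpha_1h_*+\alpha_2Q$, with $h^0$ orthogonal to $Q'$ and $\tilde Q$. By~\eqref{k1}, $(q,h)=(q,h^0)+o(1)\cN_0$.

\smallskip
\emph{Step 2: An approximate adjoint solution.} By~\eqref{dual}, there is $\sigma_0$ such that $\|e^{\sigma_0\cA^*}h^0\|_{L^2_{-a}}\le\nu$. The function $\sigma\mapsto e^{\sigma\cA^*}h^0$ belongs to $C^1([0,\sigma_0];L^2_{-a})\cap C([0,\sigma_0];H^3_{-a})$. Truncating and mollifying in $X$, we approximate it in this space by $k\in C^1([0,\sigma_0];C_c^\infty)$, supported in a fixed interval. We can thus achieve
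\begin{equation}\label{approx}
\|k(0)-h^0\|_*+\|k(\sigma_0)\|_*+\int_0^{\sigma_0}\Big(\|\partial_\sigma k-\cA^*k\|_*+|(Q',k)|\Big)d\sigma<2\nu,
\end{equation}
where $\|\cdot\|_*$ is the norm of $L^2_{-a}$. Now $1/\omega_\ell=e^{-aX}+e^{-2a\ell}e^{aX}$, and the functions in~\eqref{approx} are bounded in $L^2_a$. Hence we can fix $\ell$ so large that~\eqref{approx} holds with $\|f\|_*=\|f/\omega_\ell\|$. For this norm, $|(q,f)|\lesssim\cN_\ell\|f\|_*$.

\smallskip
\emph{Step 3: Duality.} Let $\tau\in(\tau_1,\tau_2)$ and $\sigma_1=\min(\sigma_0,\tau-\tau_1)$. We differentiate $M[k(\sigma)](\tau-\sigma)$ in $\sigma$. By~\eqref{k1} and~\eqref{k3},
\[
M[k(0)](\tau)=M[k(\sigma_1)](\tau-\sigma_1)+\int_0^{\sigma_1}\Big((q,\cA^*k-\partial_\sigma k)+\gamma\,(Q',k)+o(1)\cN_0\Big)d\sigma,
\]
where $q$, $\gamma$ and $\cN_0$ are evaluated at $\tau-\sigma$. By~\eqref{k2}, \eqref{approx} and Minkowski's inequality, the norm of the integral in $L^2(\tau_1,\tau_2)$ is at most $(C\nu+o(1))Y_\ell$.

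If $\sigma_1=\sigma_0$, the first term on the right is at most $(C\nu+o(1))\cN_\ell(\tau-\sigma_0)$. Otherwise it is evaluated at time $\tau_1$, and is at most $C'Z_0$, since $k$ has compact support. This second case occurs on an interval of length at most $\sigma_0$. Finally,
\[
|(q,h^0)-M[k(0)]|\le(C\nu+o(1))\cN_\ell .
\]
We conclude by taking $\eps$ so small that all the terms $o(1)$ are less than $\nu$.
\end{proof}

\begin{Proposition}\label{P:decay}
For small $\eps$, one has $Z+Y_0\lesssim Z_0$, uniformly in $\tau_1$ and $\tau_2$.
\end{Proposition}

\begin{proof}
The space with norm $\|\omega_0f\|+\|\omega_0f'\|$ is compactly embedded in the space with norm $\|\omega_0^2f\|$. Hence for every $\nu_1>0$ there are $h_1,\dots,h_N\in C_c^\infty(\RR)$ such that
\[
\|\omega_0^2f\|\le\nu_1\big(\|\omega_0f\|+\|\omega_0f'\|\big)+\sum_{j=1}^N|(f,h_j)|\qquad\text{for all }f .
\]
We apply this to $q$. By~\eqref{qH1}, and since $\|\omega_0r\|\le\eps\cN_0$,
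\[
Z\le C(\nu_1+\eps)Y_0+C\sum_{j=1}^N\|(q,h_j)\|_{L^2(\tau_1,\tau_2)} .
\]
We first fix $\nu_1$ so that, by~\eqref{Yl}, the first term is at most $\frac14(Z_0+Z)$ for small $\eps$. This fixes $N$ and the functions $h_j$. By Lemma~\ref{L:mom} and~\eqref{Yl}, the second term is at most $CN\nu Z+C(\nu)Z_0$. We then fix $\nu$ such that $CN\nu\le\frac14$, and finally we take $\eps$ small. This gives $Z\lesssim Z_0$, and~\eqref{Yl} gives $Y_0\lesssim Z_0$.
\end{proof}

\subsection{Nonlinear stability}\label{S:nlproof}

\begin{proof}[Proof of Theorem~\ref{T:nl}]
\emph{Step 1: Orbital stability.} Proposition~\ref{P:decay}, with $\tau_1=0$, gives
\begin{equation}\label{integ}
\int_0^{\beta\eps^3T_*}\cN_0^2\,d\tau\lesssim\|V(0)\|^2 .
\end{equation}
By~\eqref{k2}, $\int_0^{T_*}|\dot s|\,dt\lesssim\eps^{-5}\|V(0)\|^2$. With~\eqref{init}, we get $|s-1|\le C_\eps\delta\le\frac12\eps^{20}$ if $\delta_\eps$ is small. Hence $T_*=T$. Proposition~\ref{P:mono} with $\chi=1$, and~\eqref{integ}, give $\|V(t)\|\lesssim\|V(0)\|$. Together with~\eqref{init} and~\eqref{k2}, this proves the first assertion.

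\smallskip
\emph{Step 2: Convergence.} Let $T=\infty$. Since $\dot s$ is integrable, $c(t)$ converges. Let $\nu>0$. We choose a good time such that $\int_{\tau_1}^\infty\cN_0^2\,d\tau\le\nu$, and then $x_1$ so large that
\[
\int\chi_0\big(\eps(x-x_1)\big)\,\er(\tau_1)\le\nu .
\]
We apply Proposition~\ref{P:mono} with $x_0=x_1+c_\flat(t-t_1)$. As $\chi$ is bounded, we get $\int\chi\er\lesssim\nu$ at all later times. Now $c_\flat<\frac12(c_0+c_*)$. For large $t$ we thus have $\chi\ge\chi_0(0)$ on $\{x>\frac12(c_0+c_*)t\}$, and the second assertion follows.

\smallskip
\emph{Step 3: Exponential decay.} Let $\Gamma(\tau)=\|e^{aX}V\|^2$, and assume that $\Gamma(0)<\infty$. By Proposition~\ref{P:decay}, the right-hand side of~\eqref{Yl0} is at most $C\Gamma(\tau_1)$. Letting $\ell\to\infty$, we obtain by monotone convergence
\[
\Gamma(\tau_2)+\int_{\tau_1}^{\tau_2}\Gamma\,d\tau\le C_2\Gamma(\tau_1),
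\]
for every good $\tau_1$ and every $\tau_2\ge\tau_1$. Almost every time is good, so that
\[
(\tau_2-\tau_1)\Gamma(\tau_2)\le C_2\int_{\tau_1}^{\tau_2}\Gamma\,d\tau\le C_2^2\,\Gamma(\tau_1).
\]
Hence $\Gamma$ is divided by two after a time $2C_2^2$. Iterating along a sequence of good times, we obtain the third assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:cond}]
We take $\Lambda=1$. For small $\eps$, the waves satisfy~\eqref{H} with $\delta_0/4$ and $1/4$ in place of $\delta_0$ and $\Lambda$. Since $d\le3$, one has $|f|_{W^{1,\infty}}\lesssim|f|_2^{1/6}|f|_{H^3}^{5/6}$. If $\delta_{\eps,B}$ is small, then~\eqref{H} holds at $t=0$ with $\delta_0/2$ and $1/2$. As long as~\eqref{H} holds, one has $|V|_2\le C\delta$, and the same inequality restores these improved bounds. By continuity,~\eqref{H} holds on $[0,T)$.
\end{proof}

\subsection{Linear stability}

\begin{proof}[Proof of Theorem~\ref{T:lin}]
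By density we may consider smooth solutions. We fix $s=1$ and $\xi=c_*t$, and we replace $\bw-\bw_s$ everywhere with its linear part $(m(R)v+\lambda\theta U,\theta)$. By~\eqref{pair}, there is a unique decomposition
\[
e^{t\mathbb A}V_0=\tilde c(t)\,\partial_c\bU-\tilde\xi(t)\,\partial_x\bU+V(t)
\]
such that $V$ satisfies~\eqref{orth}. The projection $V_0\mapsto V(0)$ is bounded uniformly in $\eps$, with or without the weight $e^{a\eps x}$. One has
\[
\partial_tV=\mathbb AV+(\tilde\xi'-\tilde c)\,\partial_x\bU-\tilde c'\,\partial_c\bU .
\]
Testing against $\Theta_s$, and using Lemma~\ref{L:cons} and~\eqref{pair}, we get $\tilde c'=0$. We set $\gamma=\kappa(\tilde\xi'-\tilde c)/\beta$.

The equations entered the nonlinear proof through three identities. Their linear versions are as follows.
\begin{enumerate}
\item Identity~\eqref{mom} holds with the right-hand side $\cL(V,\Theta)+(\tilde\xi'-\tilde c)\langle\partial_x\bw_s,\Theta\rangle$.
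\item Lemma~\ref{L:rel} holds with equality, with $\er=\frac12(m(R)|v|^2+S''(R)\theta^2)$, with $(U,m(R))$ in place of $(u,m(\rho))$, and with $(U^\sharp,R^\sharp)=-(\tilde\xi'-\tilde c)\partial_x\bU$. To see this, multiply the equations by $v$ and $S''(R)\theta$, and use~\eqref{steady}.
\item Identity~\eqref{pid} holds with $m=m(R)$, and without the term $v\otimes v$.
\end{enumerate}
The smallness of $V$ was used only to bound the terms which are now absent, and to ensure that $\dot\xi\ge c_\flat$. Propositions~\ref{P:kdv}, \ref{P:mono} and~\ref{P:decay} therefore hold with no condition on $V$. Steps 1 and 3 above give the two estimates on $V$, and~\eqref{k2} gives the bound on $\tilde\xi'$.

In particular, $\|e^{t\mathbb A}\|_{\mathsf H\to\mathsf H}\le C_\eps(1+|t|)$ for $t\ge0$. Since $\eta$ is even,~\eqref{lin} is invariant under $(t,x,v_1,v_\perp,\theta)\mapsto(-t,-x,v_1,-v_\perp,\theta)$, so this bound also holds for $t\le0$. The Laplace transform of the group then provides the resolvent of $\mathbb A$ at every point outside $i\RR$.
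\end{proof}

\section{Overview of results and discussion}\label{S:end}

Small internal solitary waves of the first mode are spectrally and linearly stable solutions of the Euler equations (Theorem~\ref{T:lin}). They are also nonlinearly stable, with no restriction on time, unless the flow leaves the regime~\eqref{H} (Theorem~\ref{T:nl}). The mechanism is the following:
\begin{enumerate}
\item the wave overtakes the non-critical components of the perturbation, so that its shear acts on them only for a limited time;
\item the critical component follows the linearized KdV equation, whose dispersion carries it to the rear;
\item the change of speed is quadratic in the perturbation near the wave, and hence integrable in time.
\end{enumerate}

Several questions remain open. We do not know for how long~\eqref{H} holds. It is needed in our proof because small and fast eddies could carry energy towards the front. The case $J=0$, where the modified KdV or Gardner equation takes over, is not covered, and neither are waves of large amplitude or of higher modes. Finally, when $d=3$ our constants depend on the width of the channel. In a very wide channel, the critical component is expected to obey the Kadomtsev-Petviashvili equation, and Theorem~\ref{T:PW} would have to be replaced.

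\appendix

\section{Proof of Proposition~\ref{P:waves}}\label{A:waves}

We use a rescaled fixed point problem, in the manner of~\cite{FP1}. Let
\[
\cK_c=-\bmm^{-1}\big(\partial_z\bmm\,\partial_z+c^{-2}n\big),
\]
with Dirichlet conditions. This operator is self-adjoint in $L^2(\bmm\,dz)$. Its lowest eigenvalue $\mu$ is simple and vanishes at $c_0$, where its derivative with respect to $c^{-2}$ is $-1/I$. Inverting this relation defines $c=\mathfrak c(\mu)=c_0+\beta\mu+O(\mu^2)$. Let $\Pi_c$ be the corresponding spectral projection. In particular, $\Pi_{c_0}f=I^{-1}(\int\bmm f\phi\,dz)\,\phi$.

After division by $\bmm(z-\eta)$, equation~\eqref{Long} reads
\[
(\cK_c-\partial_x^2)\eta=\mathfrak n(c,z,\eta,\nabla\eta),
\]
where $\mathfrak n$ is smooth, and vanishes to second order at $(\eta,\nabla\eta)=0$. If $c=c_0$ and $\eta=A\phi$ with $A$ constant, the linear part vanishes. The quadratic part of $\bmm\,\mathfrak n$ is then that of~\eqref{Long}, namely
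\[
A^2\big(-(\bmm'\phi\phi')'+\tfrac12\bmm'\phi'^2-c_0^{-2}n'\phi^2\big).
\]
By~\eqref{JK}, its integral against $\phi$ is $A^2\big(\frac32K+\frac32(J-K)\big)=\frac32JA^2$.

Let $\mathcal X^k$ be the space of functions $H(X,z)$, even in $X$, such that $\cosh(X/2)H\in H^k$. With $c=\mathfrak c(\eps^2s)$ and $\eta=\eps^2H(\eps x,z)$, the equation becomes
\[
H=T_{\eps,s}\,\mathfrak n_{\eps,s}(H),\qquad T_{\eps,s}=(s-\partial_X^2)^{-1}\Pi_c+\eps^2(\cK_c-\eps^2\partial_X^2)^{-1}(1-\Pi_c).
\]
Here $\mathfrak n_{\eps,s}(H)=\eps^{-4}\mathfrak n(c,z,\eps^2H,\eps^3\partial_XH,\eps^2\partial_zH)$. By Taylor's formula, this is a smooth function of $\eps$, $s$ and $H\in\mathcal X^6$, with values in $\mathcal X^5$, up to $\eps=0$.

On the range of $1-\Pi_c$, the operator $\cK_c-\partial_x^2$ is uniformly coercive. Conjugating it by $\cosh(\eps x/2)$ is a perturbation of size $O(\eps)$. Let $G=(\cK_c-\eps^2\partial_X^2)^{-1}(1-\Pi_c)f$. Elliptic regularity in $(x,z)$, applied to the derivatives $\partial_X^iG$, gives
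\[
\|G\|_{\mathcal X^5}+\|\partial_zG\|_{\mathcal X^5}+\eps\|\cosh(X/2)\partial_XG\|_{H^5}\lesssim\|f\|_{\mathcal X^5}.
\]
The second term of $T_{\eps,s}$ is therefore $O(\eps)$ from $\mathcal X^5$ to $\mathcal X^6$, and so are its derivatives in $s$. Thus the map $T_{\eps,s}\mathfrak n_{\eps,s}$ and its derivatives in $(s,H)$ extend continuously to $\eps=0$.

For $\eps=0$, the equation means that $H=A(X)\phi$ and $sA-A''=A^2/\kappa$. It is solved by $A=\kappa Q_s$. At $s=1$, the linearized operator is the identity minus a compact operator, since $Q$ decays and $T_{0,1}$ is smoothing. An element of its kernel has the form $h\phi$, where $h$ is even and $-h''+h-2Qh=0$. The decaying solutions of this equation are multiples of the odd function $Q'$, so $h=0$. The implicit function theorem concludes the proof.\qed

\section{Proof of Lemma~\ref{L:ell}}\label{A:ell}

By Poincar\'e's inequality on $\Sigma$, the linear form $f\mapsto\int F\,(f-\int_\Sigma f)$ is bounded by $C|F|_2|\nabla f|_2$. The Lax-Milgram lemma gives the existence and uniqueness of $\Xi_\varrho[F]=\nabla f/\varrho$.

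More generally, let $\Xi\in L^2$ be tangent, with $\dv\Xi=F$ and $\varrho\,\Xi=\nabla f+G$, where $G\in L^2$. The flux $\int_\Sigma\Xi_1$ is constant and square integrable, hence zero. Let $\tilde f=f-\int_\Sigma f$. For a bounded weight $w$,
\[
\int w^2\varrho|\Xi|^2=\int w^2\,\Xi\cdot(\nabla\tilde f+G)=\int w^2\,\Xi\cdot G-\int\big(w^2F+2ww'\Xi_1\big)\tilde f .
\]
Moreover $|w\tilde f|_2\lesssim|w\Xi|_2+|wG|_2$. If $|w'|\le2\alpha w$ and $\alpha$ is small, we deduce
\begin{equation}\label{wL2}
|w\Xi|_2\lesssim|wF|_2+|wG|_2 .
\end{equation}
This extends to unbounded weights by truncation. We apply it to $\Xi_\varrho[F]-\Xi_{\bmm}[F]$, with coefficient $\bmm$, zero divergence, and $G=(\bmm-\varrho)\Xi_\varrho[F]$. This gives the second estimate of the lemma.

For the first one, let $\Xi=\nabla f/\varrho$. Then $\Delta f=\varrho F+\varrho^{-1}\nabla\varrho\cdot\nabla f$, with Neumann conditions. Let $\Omega_i=(i,i+1)\times\Sigma$ and $\Omega_i^*=(i-1,i+2)\times\Sigma$. We reflect $f$ evenly across the walls, and apply the local Calder\'on-Zygmund estimate twice, first in $L^2$ and then in $L^j$. Since $H^1\subset L^6$, we get
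\[
|\Xi|_{W^{1,j}(\Omega_i)}\lesssim|F|_{L^j(\Omega_i^*)}+|\Xi|_{L^2(\Omega_i^*)}\lesssim\sum_{k\in\mathbb Z}e^{-2\alpha|i-k|}|F|_{L^j(\Omega_k)} .
\]
The last inequality is~\eqref{wL2} with the weight $e^{-2\alpha|x-i|}$. If $|w'|\le\alpha w$, then $w(i)\le e^{\alpha|i-k|}w(k)$. We multiply by $w(i)$, and conclude by Young's inequality for sequences.\qed

\end{document}
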